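\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ad}{ad}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
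\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[A complete intersection dichotomy]{A complete intersection dichotomy in stable derived categories of commutative Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the commutative Noetherian rings $R$ for which Neeman's classification of localizing subcategories has an analogue in the homotopy category of injective $R$-modules, or in the stable derived category of $R$.
If $R$ is locally a complete intersection, the localizing subcategories correspond to the subsets of a set.
For every other ring they form a proper class, and they all admit colocalization functors if and only if Vop\v{e}nka's principle holds.
\end{abstract}
\maketitle

\section{Introduction}

In what follows, $R$ always stands for a commutative Noetherian ring and $\cD$ for its unbounded derived category.
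By a theorem of Neeman \cite{N}, the localizing subcategories of $\cD$ correspond to the subsets $W$ of $\Spec R$.
The inclusion of each of them has a right adjoint $\gamma_W$.
Nakamura and Yoshino \cite{NY} called $\gamma_W$ a colocalization functor, and showed that it satisfies local duality and vanishing theorems like those for local cohomology.
Their theory rests on two facts: localizing subcategories are described by supports, and colocalization functors always exist.

The lattice of localizing subcategories of $\cD$ carries no information about the singularities of $R$.
For such information one passes to the homotopy category $\cK=K(\Inj R)$ of complexes of injective modules, which is the natural setting for Grothendieck duality of unbounded complexes \cite{IK}.
Its full subcategory $\cS$ of acyclic complexes is the \emph{stable derived category} of Krause \cite{K1}.
The quotient $\cK/\cS$ is $\cD$, and the compact objects of $\cS$ form the singularity category of $R$, up to direct summands.

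Neeman's theorem was extended to $\cK$ for group algebras of elementary abelian groups by Benson, Iyengar and Krause \cite{BIK1}.
Stevenson \cite{St} extended it to $\cS$ for rings with hypersurface singularities and for complete intersections in regular rings.
For compact objects, Takahashi \cite{T} has obtained classification theorems over many rings that are not complete intersections.
One may therefore ask for which rings Neeman's theorem has an analogue in $\cK$ or $\cS$.
Our main result answers this question, with no restriction on characteristic or dimension.

\begin{theorem}[Theorem \ref{dichotomy}]\label{dichotomy intro}
Let $\cT$ be $\cK$ or $\cS$. The following conditions are equivalent:
\begin{enumerate}
\item[$(1)$] $R_\fp$ is a complete intersection for every $\fp\in\Spec R$;
\item[$(2)$] the localizing subcategories of $\cT$ are in order-isomorphic correspondence with the subsets of some set;
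\item[$(3)$] the localizing subcategories of $\cT$ form a set.
\end{enumerate}
\end{theorem}

Thus a single prime at which $R$ is not a complete intersection rules out any classification by supports.
In particular, no ring action can then stratify $\cK$ or $\cS$ in the sense of \cite{BIK2}.
This applies even to $k[x,y]/(x,y)^2$, whose singularity category has no nontrivial thick subcategory.
Since $\cS$ is the stable module category when $R$ is self-injective, we also obtain the following.

\begin{corollary}
Let $R$ be an Artinian Gorenstein local ring. The localizing subcategories of the stable category of all $R$-modules form a set if and only if $R$ is a complete intersection.
\end{corollary}

The existence of colocalization functors obeys the same dichotomy, up to a large cardinal axiom.

\begin{theorem}[Theorem \ref{existence}]\label{existence intro}
Let $\cT$ be $\cK$ or $\cS$. The following conditions are equivalent:
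\begin{enumerate}
\item[$(1)$] every localizing subcategory of $\cT$ admits a colocalization functor;
\item[$(2)$] every localizing subcategory of $\cT$ is generated by a set;
\item[$(3)$] $R$ is locally a complete intersection, or Vop\v{e}nka's principle holds.
\end{enumerate}
\end{theorem}

The sufficiency of Vop\v{e}nka's principle is due to Casacuberta, Guti\'errez and Rosick\'y \cite{CGR}, who were addressing questions raised in \cite{HPS}.
The implication $(1)\Rightarrow(2)$ of Theorem \ref{dichotomy intro} is a reduction to Stevenson's theorem.
What is new is the treatment of an arbitrary ring that is not locally a complete intersection.
A related earlier result is Stanley's construction \cite{Sta} of a proper class of $t$-structures on the derived category of $\mathbb{Z}$.

In \S 2, we fix notation and introduce a homological functor with values in modules over the Ext-algebra of a residue field.

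In \S 3, we show that a suitable subalgebra $A$ of this Ext-algebra has trivial centre.
We rely on Halperin's theorem on deviations \cite{Ha}, and on the idea of depth from \cite{FHJLT,FHT}.

In \S 4, we construct arbitrarily large families of flat $A$-modules that behave like distinct simple objects.
Modules of rank one and rigid systems of subspaces are classical tools in abelian group theory \cite{GT}, and we use an embedding theorem of G\"obel and Prze\'zdziecki \cite{GP}.
Lemma \ref{small} is modelled on an argument of Chase \cite{Ch}.
Proposition \ref{wide} is a transfinite form of Ringel's simplification \cite{Ri}.

These modules yield localizing subcategories in \S 5. Finally, \S 6 treats complete intersections and finishes the proofs.

\section{Colocalization functors}

Statements about classes are understood in von Neumann--Bernays--G\"odel set theory with global choice.

A full subcategory $\cL$ of a triangulated category $\cT$ with direct sums is \emph{localizing} if it is triangulated and closed under direct sums.
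The localizing subcategory generated by a class $\mathcal{A}$ is written $\Loc\mathcal{A}$.
A \emph{colocalization functor} for $\cL$ is a right adjoint to the inclusion $\cL\hookrightarrow\cT$.
If $\cT$ is compactly generated, then Brown representability holds in $\cT$, and every localizing subcategory generated by a set admits a colocalization functor; see \cite[\S 5, \S 7]{K2}.

We use the following results of \cite{K1}.
Both $\cK$ and $\cS$ are compactly generated.
If $M$ is a bounded complex of finitely generated modules with injective resolution $iM$, then $iM$ is compact in $\cK$, and $\Hom_\cK(iM,Z)\cong H^0\Hom_R(M,Z)$ for $Z\in\cK$.
The objects $iM$, with $M$ a finitely generated module, generate $\cK$.

Let $\cT$ be $\cK$ or $\cS$, and let $\fp\in\Spec R$.
We write $\cT(\fp)$ for the localizing subcategory of objects of $\cT$ isomorphic to complexes whose terms are direct sums of copies of $E_R(R/\fp)$.
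It does not change when $R$ is replaced by the completion of $R_\fp$.
The next lemma is an instance of the local-global principle of \cite{BIK2}.

\begin{lemma}\label{local-global}
The assignment $\cL\mapsto(\cL\cap\cT(\fp))_\fp$ is an order isomorphism from the localizing subcategories of $\cT$ to the families of localizing subcategories of the $\cT(\fp)$.
\end{lemma}

\begin{proof}
Put $\varGamma_\fp Z=\Gamma_{V(\fp)}(Z_\fp)$, formed termwise.
This is an exact functor $\cK\to\cK(\fp)$ preserving direct sums.
It is the identity on $\cK(\fp)$ and zero on $\cK(\fq)$ for $\fq\ne\fp$.
Hence it suffices to show that $\Loc Z=\Loc\{\varGamma_\fp Z\mid\fp\in\Spec R\}$.

Let $C$ be the extended \v{C}ech complex on generators of $\fp$, localized at $\fp$.
Let $P(\fp)\to C$ be a right bounded free resolution, with cone $D$.
For finitely generated $M$, the complex $\Hom_R(M,D\otimes_RZ)\cong D\otimes_R\Hom_R(M,Z)$ is acyclic, so $D\otimes_RZ=0$ in $\cK$.
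For an injective module $I$, the map $\varGamma_\fp I\to C\otimes_RI$ is a homotopy equivalence.
As $C$ is bounded, applying $\Hom_R(M,-)$ shows that $\varGamma_\fp Z\cong C\otimes_RZ$ in $\cK$.
Thus $\varGamma_\fp Z\cong P(\fp)\otimes_RZ$.

Identify $\cD$ with the homotopy category of $K$-projective complexes.
The support of $P(\fp)$ is $\{\fp\}$, so Neeman's theorem gives $\Loc R=\Loc\{P(\fp)\mid\fp\in\Spec R\}$.
Now apply the functor $-\otimes_RZ\colon\cD\to\cK$.
\end{proof}

From here to the end of \S 5, \emph{we fix a prime $\fp$ such that $R_\fp$ is not a complete intersection}.
Let $k$ be the residue field of $R_\fp$, and let $G\in\cK(\fp)$ be its minimal injective resolution. We set
\[
U=\Ext^*_{R_\fp}(k,k),\qquad H(Z)=\bigoplus_{n\in\mathbb{Z}}\Hom_\cK(G[-n],Z_\fp).
\]
Since $G$ is compact in $K(\Inj R_\fp)$, the functor $H$ from $\cK$ to graded right $U$-modules is homological and preserves direct sums.
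If $P$ is a direct sum of shifts of $G$, then $H(P)$ is free.
In that case, for a complex $Z$ of injective $R_\fp$-modules, $H$ identifies $\Hom_\cK(P,Z)$ with the $U$-linear maps $H(P)\to H(Z)$ of degree zero.

\begin{lemma}\label{realize}
Let $M$ be a graded right $U$-module having a graded free resolution of length one, with $\Tor^U_*(M,k)=0$.
Then $M\cong H(Z)$ for some $Z\in\cS$.
\end{lemma}

\begin{proof}
The resolution is $H(f)$ for a morphism $f\colon P_1\to P_0$ between direct sums of shifts of $G$.
The cone $Z$ of $f$ satisfies $H(Z)\cong M$.
Elements of $U$ of positive degree act as zero on the cohomology of $G$.
So the total cohomology of $P_i$ is naturally $H(P_i)\otimes_Uk$.
By the hypothesis on $\Tor$, the map $f$ is a quasi-isomorphism.
\end{proof}

\section{Auxiliary results on Ext-algebras}

The algebra $U$ is the universal enveloping algebra of the homotopy Lie algebra $\pi=\bigoplus_{n\ge1}\pi^n$ of $R_\fp$, and each $\pi^n$ is finite-dimensional.
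The Poincar\'e--Birkhoff--Witt (PBW) theorem holds for $U$ in every characteristic; see \cite[\S 10]{Av}.
Since $R_\fp$ is not a complete intersection, Halperin's theorem \cite{Ha} gives
\begin{equation}\label{Halperin}
\pi^n\neq0\quad\text{for all }n\ge1.
\end{equation}

We fix a homogeneous basis of $\pi$ and call its elements \emph{variables}.
Brackets are graded commutators, and the words \emph{commute} and \emph{central} are used in the graded sense.
The \emph{order} of $u\in U$ is the least $l$ such that $u$ is a linear combination of products of at most $l$ variables.
The associated graded ring $\gr U$ is the tensor product of the polynomial ring on the even variables and the exterior algebra on the odd ones.
We write $\ini(u)\in\gr U$ for the leading form of $u$.

Let $U_N$ be the subalgebra generated by $\pi^{\ge N}$, and let $J_n$ be the ideal of $U$ generated by $\pi^{>n}$.
Then $U/J_n$ is the enveloping algebra of $\pi/\pi^{>n}$, and $J_n$ vanishes in degrees at most $n$.
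A variable of degree $n$ is central in $U/J_n$, and is a nonzerodivisor there if $n$ is even.

We regard $U$ as a Hopf algebra in which $\pi$ is primitive.
A connected Hopf algebra is free on either side over every Hopf subalgebra \cite[Theorem 4.4]{MM}.
The leading form of a primitive element is primitive in $\gr U$.
Induction on the order therefore shows that the primitive elements of $U$ are spanned by the variables and, in characteristic $p>0$, by the powers $y^{p^e}$ of the even variables.
Since $[y^{p^e},b]=(\ad y)^{p^e}b$, we obtain
\begin{equation}\label{primitive}
[\pi,z]\subseteq\pi\quad\text{for every primitive }z.
\end{equation}

A \emph{filtration} of a graded module $M$ is a chain $(M_\alpha)$ of graded submodules, indexed by ordinals and continuous at limits, that starts with $0$ and has union $M$.
We say that $M$ is \emph{filtered by} a class $\cX$ if each factor $M_{\alpha+1}/M_\alpha$ of some filtration is zero or isomorphic to a member of $\cX$.
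The class of such modules is denoted by $\Filt\cX$.

\begin{lemma}\label{induce}
Let $X$ be a graded right $U_N$-module. As a $U_N$-module, $X\otimes_{U_N}U$ contains $X$ and is filtered by shifts of $X$.
\end{lemma}

\begin{proof}
By the PBW theorem, $U$ is a free left $U_N$-module on the ordered monomials $w$ in the variables of degree less than $N$.
Let $F_l$ be the submodule spanned by those of length at most $l$. It contains all elements of order at most $l$.
Suppose that $w$ has length $l$ and $a\in\pi^{\ge N}$.
Then $[w,a]$ is a sum of products of $l$ elements of $\pi$, one of which lies in $\pi^{\ge N}$.
Moving that factor to the left shows that $[w,a]\in F_{l-1}$.
Hence $F_l$ is a sub-bimodule, and the submodules $X\otimes_{U_N}F_l$ have direct sums of shifts of $X$ as factors.
\end{proof}

The following fact is known from \cite{FHJLT}. We include a short proof.

\begin{lemma}\label{depth}
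The graded module $\Ext^i_U(k,U)$ is nonzero for some $i$.
\end{lemma}

\begin{proof}
Let $Y$ be the Koszul complex on generators of $\fp$ with coefficients in $E_R(R/\fp)$.
Its cohomology is nonzero and has finite length over $R_\fp$.
So $Y$ is a nonzero object of the thick subcategory generated by $G$, and $H(Y)$ is finite-dimensional.
If the lemma fails, then $\Ext^i_U(H(Y),U)=0$ for all $i$.

Starting from $Y_0=Y$, choose triangles
\[
P_i\longrightarrow Y_i\xrightarrow{\ g_i\ }Y_{i+1}\xrightarrow{\ \delta_i\ }P_i[1],
\]
where $P_i$ is a direct sum of shifts of $G$ and $H(P_i)\to H(Y_i)$ is surjective.
Then $H(g_i)=0$, and $H(Y_i)$ is a shifted $i$th syzygy of $H(Y)$.

We claim that any $f\colon Y\to G[n]$ can be written as $f_ig_{i-1}\cdots g_0$, for every $i$.
Suppose that $f_i$ is given. If $i=0$, then $H(f_0)=0$.
If $i>0$, the vanishing of $\Ext^i$ gives $H(f_i)=H(\psi\delta_{i-1})$ for some $\psi$, and we replace $f_i$ by $f_i-\psi\delta_{i-1}$.
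Now $H(f_i)=0$, so $f_i$ vanishes on $P_i$ and factors through $g_i$. This proves the claim.

Since $Y$ is built from $G$ in finitely many steps, $g_{i-1}\cdots g_0=0$ for large $i$.
Thus $\Hom_\cK(Y,G[n])=0$ for all $n$. This forces $\Hom_\cK(Y,Y)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{centre}
There is $N$ such that the centre of $U_N$ is $k$.
\end{proposition}

\begin{proof}
Suppose not. Let $Z_N$ be the space of primitive central elements of $U_N$.

\emph{Step 1: $Z_N\ne0$ for arbitrarily large $N$.}
Fix $N$. Consider the nonzero homogeneous elements of $U_N$ of positive degree that commute with $\pi^{\ge M}$ for some $M\ge N$.
There are such elements by assumption; let $u$ be one of least degree.
Write $\Delta u=u\otimes1+1\otimes u+\sum u_i'\otimes u_i''$, where the factors are homogeneous of positive degree and the $u_i''$ are linearly independent.
For $y\in\pi$ of large degree we have
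\[
\sum[y,u_i']\otimes u_i''+\sum\pm u_i'\otimes[y,u_i'']=0.
\]
The two sums lie in different bidegrees, so $[y,u_i']=0$.
By minimality all $u_i'$ vanish, and $u$ is primitive.

The iterated brackets of $u$ with elements of $\pi^{\ge N}$ commute with the ideal $\pi^{\ge M}$, and they lie in $\pi$ by \eqref{primitive}.
If one of them is nonzero of degree at least $M$, it belongs to $Z_M$.
Otherwise a nonzero one of maximal degree, or $u$ itself if there is none, belongs to $Z_N$.

\emph{Step 2: a commutative Hopf subalgebra.}
Let $C$ be the subalgebra generated by all the $Z_N$.
It is a commutative Hopf subalgebra, and it is stable under $\ad\pi$.
Choose nonzero homogeneous $z_j\in Z_{N_j}$ with $N_{j+1}>|z_j|$.
Replacing an odd element by its square when that square is nonzero, we may arrange that $z_j^2=0$ whenever $z_j$ is odd.
If $z_j$ is even, then $\ini(z_j)$ is a polynomial in even variables.

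The forms $\ini(z_j)$ involve pairwise disjoint sets of variables.
Hence the monomials in the $z_j$, with exponent at most one in each odd $z_j$, have linearly independent leading forms.
In particular, no $z_j$ lies in the subalgebra generated by the others.

It follows that a finitely generated Hopf subalgebra $C'$ of $C$ contains only finitely many $z_j$.
Indeed, it would otherwise contain a strictly increasing sequence of Hopf subalgebras.
By freeness, their augmentation ideals would generate a strictly increasing sequence of ideals in the Noetherian ring $C'$.

\emph{Step 3: vanishing of $\Tor$.}
Let $U^\vee$ be the graded dual of $U$, viewed as a left module.
It is injective over every Hopf subalgebra of $U$, and it is a union of finite-dimensional submodules.
A class in $\Tor^C(k,U^\vee)$ comes from $\Tor^{C'}(k,V)$, where $C'\subseteq C$ is a finitely generated Hopf subalgebra and $V\subseteq U^\vee$ is a finite-dimensional submodule.
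Choose $z=z_j\notin C'$ of degree so large that $zV=0$, and put $C''=C'[z]$.

As $C''$ is free over $C'$, the $C''$-module $W=C''/(C'^{+}C''+z^2C'')$ has basis $1,z$.
Let $C''$ act diagonally on $V\otimes_kW$.
After a shift, we have a $C''$-linear embedding $\iota\colon V\cong V\otimes z\subseteq V\otimes_kW$.
Up to sign, $\iota$ is the $C'$-linear map $v\mapsto v\otimes1$ followed by multiplication by $z$.
Since $z$ is central in $C''$ and annihilates $k$, it acts as zero on $\Tor^{C''}(k,-)$.
So $\iota$ induces the zero map $\Tor^{C'}(k,V)\to\Tor^{C''}(k,V\otimes_kW)$.
By injectivity, the inclusion $V\subseteq U^\vee$ factors through $\iota$.
Therefore $\Tor^C_*(k,U^\vee)=0$.

Finally, $C^+U$ is a two-sided ideal, because $C$ is stable under $\ad\pi$.
The quotient $\bar U=U/C^+U$ satisfies $\bar U\otimes^{\rm L}_UU^\vee\cong k\otimes^{\rm L}_CU^\vee=0$.
Hence $k\otimes^{\rm L}_UU^\vee=0$.
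Taking graded duals gives $\Ext^*_U(k,U)=0$, contrary to Lemma \ref{depth}.
\end{proof}

We fix such an $N$ and put $A=U_N$.

\begin{definition}
A homogeneous element $s\in A$ is \emph{admissible with variable $y$} if $y$ is an even variable in $A$ and, for some $q\ge1$,
\[
\ini(s)=y^q\quad\text{and}\quad s\equiv y^q\pmod{J_{|y|}}.
\]
A \emph{type} is a sequence $\tau=(s_1,s_2,\dots)$ of admissible elements with distinct variables, such that no nonzero homogeneous element of $A$ of positive degree commutes with almost all $s_n$.
Two types are \emph{disjoint} if they have no variable in common.
\end{definition}

\begin{proposition}\label{types}
There exist six pairwise disjoint types.
\end{proposition}

\begin{proof}
Let $0\ne u\in A$ be homogeneous of degree $d>0$.
We first find $c\in A$ of even degree with $[u,c]\ne0$.
By Proposition \ref{centre}, $[u,b]\neq0$ for some variable $b\in A$. If $b$ is even, take $c=b$.
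Otherwise use \eqref{Halperin} to choose an odd variable $b'$ with $|b'|>d+|b|$, and take $c=bb'$.
Modulo $J_{|b'|}$ we have $[u,c]\equiv[u,b]b'$, which is nonzero by the PBW theorem.

Next, let $y\in A$ be an even variable of arbitrarily large degree.
Choose $q$ with $q|y|-|c|>|y|$ and such that $q-1$ exceeds the order of $c$.
By \eqref{Halperin} there is a variable $y'$ of degree $q|y|-|c|$.
The elements $y'$, $y^q$ and $y^q+cy'$ are admissible.
If $u$ commuted with all three, we would get $[u,c]y'=0$, which is impossible.
So $u$ fails to commute with admissible elements whose variables have arbitrarily large degree.

Since $A^d$ is finite-dimensional, there is a finite set of admissible elements, with distinct variables of degree beyond any given bound, whose common centralizer in $A^d$ is zero.
List the pairs $(i,d)$ with $0\le i\le5$ and $d>0$ so that each occurs infinitely often.
At each occurrence of $(i,d)$, append such a finite set, with variables not used before, to the $i$th sequence.
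\end{proof}

\section{Rigid flat modules}

In this section, modules are graded right $A$-modules, and $\Hom$ and $\Ext$ refer to degree zero.
We write $M(d)$ for the shifts of $M$, and $\Hom^*(L,M)=\bigoplus_d\Hom(L,M(d))$.
Note that $\Hom^*(L,M)=0$ whenever this holds for every factor of a filtration of $L$.

For a type $\tau=(s_n)$, let $I_\tau$ be the module with homogeneous generators $g_0,g_1,\dots$, where $|g_0|=0$, and relations
\[
g_{n-1}=g_ns_n\qquad(n\ge1).
\]
It is the union of the free modules $g_nA$, and $g_nA/g_{n-1}A$ is a shift of $A/s_nA$.
Thus $I_\tau$ is flat, $I_\tau\otimes_Ak=0$, and the presentation above is a free resolution of length one.

\begin{definition}
A module $M$ is \emph{$\tau$-reduced} if right multiplication by each $s_n$ is injective on $M$ and $\Hom^*(I_\tau,M)=0$.
It is \emph{$\tau$-complete} if $\Ext^1(I_\tau(d),M)=0$ for all $d$.
\end{definition}

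Completeness means that every homogeneous system of equations $x_n=a_n+x_{n+1}s_{n+1}$ $(n\ge0)$ with $a_n\in M$ has a solution in $M$.

\begin{lemma}\label{rank one}
Let $\tau$ and $\tau'$ be disjoint types.
\begin{enumerate}
\item[$(1)$] A module filtered by $\tau$-reduced modules is $\tau$-reduced.
\item[$(2)$] The modules $A$, $I_{\tau'}$, and $A/s'A$ for $s'$ in $\tau'$, are $\tau$-reduced.
\item[$(3)$] For a graded vector space $V$, the natural map $V\to\Hom^*(I_\tau,V\otimes_kI_\tau)$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $s_n$ acts injectively on $M$ and on all the $M/M_\alpha$.
If $f\colon I_\tau\to M(d)$ is nonzero, then $f(g_0)\ne0$, say $f(g_0)\in M_{\alpha+1}\setminus M_\alpha$.
By injectivity on $M/M_{\alpha+1}$, all $f(g_n)$ lie in $M_{\alpha+1}$.
This gives a nonzero map to a factor, a contradiction.

(2) Let $s$ and $s'$ be admissible with different variables.
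Since $\ini(s')$ is a nonzerodivisor, $\gr(A/s'A)=\gr A/(\ini(s'))$, and $\ini(s)$ acts injectively on this module.
Hence $s$ acts injectively on $A/s'A$, as it does on $A$.
These two modules vanish in negative degrees, while $|g_n|\to-\infty$.
So they receive no nonzero map from a shift of $I_\tau$.
The assertion for $I_{\tau'}$ follows from (1).

(3) A map to a direct sum of shifts of $I_\tau$ has zero component wherever the image of $g_0$ does.
So we may assume that $V=k$.
Let $f$ be an endomorphism of $I_\tau$ of degree $d$, with $f(g_0)\in g_mA$.
For $n\ge m$, the elements $s_1,\dots,s_n$ act injectively on $I_\tau/g_nA$, by the proof of (2).
Hence $f(g_n)=g_nu_n$ with $u_n\in A^d$, and
\[
u_ns_n=s_nu_{n-1}\qquad(n>m).
\]
Let $y$ be the variable of $s_n$. For large $n$ we have $|y|\ge d$.
Since $s_n$ is a central nonzerodivisor modulo $J_{|y|}$, it follows that $u_n=u_{n-1}$.
Thus $u_n$ is eventually a fixed element commuting with almost all $s_n$.
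It must be a scalar, and so must $f$.
\end{proof}

The next lemma is the key point. It says that complete modules behave like finitely generated ones with respect to reduced filtrations.

\begin{lemma}\label{small}
Let $\sigma$ be a type, and let $X$ be a $\sigma$-complete module filtered by shifts of modules of the form $I_\tau$.
Let $(M_\alpha)$ be a filtration of a module $M$ with $\sigma$-reduced factors.
For every nonzero $f\colon X\to M$ there is $\alpha$ with $f(X)\subseteq M_{\alpha+1}$ and $f(X)\not\subseteq M_\alpha$.
\end{lemma}

\begin{proof}
Write $\sigma=(s_n)$. Each $M/M_\alpha$ is $\sigma$-reduced by Lemma \ref{rank one}.
For homogeneous $x\in X$, let $r(x)$ be the least $\alpha$ with $f(x)\in M_\alpha$.
It is zero or a successor.
Let $\rho$ be the supremum of the $r(x)$. We must show that it is attained, so suppose that it is not.

Let $\rho(e)$ be the supremum of $r$ on $X^e$.
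Since $r(xs_1)=r(x)$, we have $\rho(e)\le\rho(e+|s_1|)$.
Hence, on each residue class modulo $|s_1|$, the ordinal $\rho(e)$ is constant for $e\ll0$.
For every integer $D$, each $I_\tau$ is generated in degrees at most $D$, and therefore so is $X$.
Consequently there is a residue class on which $\rho(e)=\rho$ identically.
Choose $d$ such that $e_n=d-|s_n\cdots s_1|$ lies in this class for infinitely many $n$.

A nonzero homogeneous element of $M/M_\alpha$ cannot be divisible by $s_l\cdots s_{n+1}$ for all $l>n$.
Indeed, the quotients would be unique, and would define a nonzero map from a shift of $I_\sigma$.
So we can choose inductively integers $n_1<n_2<\cdots$ and elements $a_{n_j}\in X^{e_{n_j}}$ such that the ordinals $\alpha_j=r(a_{n_j})$ satisfy $0=\alpha_0<\alpha_1<\cdots$ and
\begin{equation}\label{not divisible}
f(a_{n_j})\notin M_{\alpha_{j-1}}+Ms_{n_{j+1}}\cdots s_{n_j+1}.
\end{equation}
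Put $a_n=0$ for all other $n$.
By completeness there are $x_n\in X^{e_n}$ with $x_n=a_n+x_{n+1}s_{n+1}$.

Let $\delta=\sup\alpha_j$.
Modulo $M_\delta$, the elements $f(x_n)$ define a map from a shift of $I_\sigma$, which must vanish.
Hence $f(x_0)\in M_{\alpha_{j-1}}$ for some $j$.
Modulo $M_{\alpha_{j-1}}$ we now have $0=f(x_0)=f(x_{n_j})s_{n_j}\cdots s_1$, and so $f(x_{n_j})=0$.
Since $x_{n_j}=a_{n_j}+x_{n_{j+1}}s_{n_{j+1}}\cdots s_{n_j+1}$, this contradicts \eqref{not divisible}.
\end{proof}

\begin{proposition}\label{wide}
Let $\cX$ be a class of $\sigma$-reduced, $\sigma$-complete modules, each filtered by shifts of modules of the form $I_\tau$.
Assume that every nonzero map between members of $\cX$ is bijective.
Then $\Filt\cX$ is closed under kernels, cokernels, extensions and direct sums.
\end{proposition}

\begin{proof}
Only kernels and cokernels require proof.
Let $f\colon L\to M$ be a map, and let $(L_\alpha)$ and $(M_\beta)$ be filtrations with factors in $\cX$.
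Call a submodule $M'\subseteq M$ \emph{good} if each surjection
\[
M_{\beta+1}/M_\beta\longrightarrow(M_{\beta+1}+M')/(M_\beta+M')
\]
is bijective or zero. In that case $M/M'\in\Filt\cX$.
The union of a chain of good submodules is good.

We prove by induction that every $f(L_\alpha)$ is good.
Suppose this holds for $\alpha$, and give $\bar M=M/f(L_\alpha)$ the induced filtration.
Let $g_\alpha\colon L_{\alpha+1}/L_\alpha\to\bar M$ be the map induced by $f$.
If $g_\alpha=0$, there is nothing to prove.
Otherwise Lemma \ref{small} gives $\beta$ such that $g_\alpha$ takes values in $\bar M_{\beta+1}$ and induces a nonzero map to $\bar M_{\beta+1}/\bar M_\beta$.
That map is bijective.
Hence $g_\alpha$ is injective and $\bar M_{\beta+1}=\bar M_\beta\oplus\Image g_\alpha$.
Dividing by $\Image g_\alpha$ kills the $\beta$th factor and leaves the others unchanged, so $f(L_{\alpha+1})$ is good.

It follows that the cokernel of $f$ lies in $\Filt\cX$.
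The factors of the filtration $(L_\alpha\cap\Ker f)$ are the modules $\Ker g_\alpha$, and each of them is $0$ or $L_{\alpha+1}/L_\alpha$.
So $\Ker f\in\Filt\cX$.
\end{proof}

A \emph{graph} is a set with a binary relation, and morphisms of graphs are the maps preserving the relation.
A \emph{four-subspace system} is a $k$-vector space $V_0$ with subspaces $V_1,\dots,V_4$.
G\"obel and Prze\'zdziecki \cite{GP} constructed, over any field $k$, a functor $\Gamma\mapsto V(\Gamma)$ from graphs to four-subspace systems such that
\begin{equation}\label{graphs}
k[\Hom(\Gamma,\Gamma')]\longrightarrow\Hom(V(\Gamma),V(\Gamma'))\quad\text{is bijective.}
\end{equation}
Here $k[S]$ denotes the vector space with basis $S$.

Fix pairwise disjoint types $\tau_0,\dots,\tau_4,\sigma$, as provided by Proposition \ref{types}.

\begin{theorem}\label{rigid}
To each graph $\Gamma$ one can assign a nonzero module $X_\Gamma$ such that:
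\begin{enumerate}
\item[$(1)$] $X_\Gamma$ is filtered by shifts of $I_{\tau_0},\dots,I_{\tau_4},I_\sigma$;
\item[$(2)$] $X_\Gamma$ is $\sigma$-reduced and $\sigma$-complete;
\item[$(3)$] $\Hom^*(X_\Gamma,X_{\Gamma'})$ is concentrated in degree zero and embeds $k$-linearly in $k[\Hom(\Gamma,\Gamma')]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $I_0=I_{\tau_0}$, and let $1\le j\le4$.
The filtration $(g_nA)$ of $I_0$ has $\tau_j$-reduced factors, and the identity of $I_0$ violates the conclusion of Lemma \ref{small}.
So $I_0$ is not $\tau_j$-complete.
We may therefore choose a shift $I_j$ of $I_{\tau_j}$ and a nonzero class $\varepsilon_j\in\Ext^1(I_j,I_0)$.

Let $V=V(\Gamma)$, which is nonzero by \eqref{graphs}.
Pushing out the extensions $V_j\otimes\varepsilon_j$ along the inclusions $V_j\subseteq V_0$ gives an exact sequence
\[
0\longrightarrow V_0\otimes_kI_0\longrightarrow Y\longrightarrow\bigoplus_{j=1}^4V_j\otimes_kI_j\longrightarrow0.
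\]
Define $Y'$ in the same way from $V'=V(\Gamma')$.
By Lemma \ref{rank one}, a homogeneous map $f\colon Y\to Y'$ preserves the submodules on the left.
On the outer terms it induces maps $f_j\otimes1$ with $f_j\colon V_j\to V_j'$ linear, and these vanish unless $f$ has degree zero.
The $f_j$ determine $f$, since $\Hom^*(I_j,V_0'\otimes_kI_0)=0$ for $j\ge1$.

For $v\in V_j$, compatibility with the extension classes gives $f_0(v)\otimes\varepsilon_j=f_j(v)\otimes\varepsilon_j$ in $\Ext^1(I_j,V_0'\otimes_kI_0)$.
Applying linear forms on $V_0'$ shows that $f_0(v)=f_j(v)$.
Thus $\Hom^*(Y,Y')$ is concentrated in degree zero and embeds in $\Hom(V,V')$.

We now complete $Y$, which is $\sigma$-reduced.
Define a continuous chain $(Y_\alpha)_{\alpha\le\omega_1}$ with $Y_0=Y$ by the universal extensions
\[
0\longrightarrow Y_\alpha\longrightarrow Y_{\alpha+1}\longrightarrow\bigoplus_{d\in\mathbb{Z}}\Ext^1(I_\sigma(d),Y_\alpha)\otimes_kI_\sigma(d)\longrightarrow0,
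\]
and put $X_\Gamma=Y_{\omega_1}$. Then (1) holds.
By Lemma \ref{rank one}(3), the connecting map to $\Ext^1(I_\sigma(d),Y_\alpha)$ is bijective for every $d$. Hence
\[
\Hom^*(I_\sigma,Y_{\alpha+1})=\Hom^*(I_\sigma,Y_\alpha),
\]
and the map $\Ext^1(I_\sigma(d),Y_\alpha)\to\Ext^1(I_\sigma(d),Y_{\alpha+1})$ is zero.

The elements of $\sigma$ act injectively on $X_\Gamma$ and on each $X_\Gamma/Y_\alpha$.
So a homogeneous map $I_\sigma\to X_\Gamma$ takes values in any $Y_\alpha$ containing the image of $g_0$.
Transfinite induction now shows that $X_\Gamma$ is $\sigma$-reduced.
Every sequence in $X_\Gamma$ lies in some $Y_\alpha$ with $\alpha<\omega_1$, and the associated system of equations is solvable in $Y_{\alpha+1}$.
This proves (2).

Finally, $X_\Gamma/Y$ is filtered by shifts of $I_\sigma$, so $\Hom^*(X_\Gamma,X_{\Gamma'})$ embeds in $\Hom^*(Y,X_{\Gamma'})$.
The module $X_{\Gamma'}/Y'$ is $\tau_j$-reduced for $0\le j\le4$, so $\Hom^*(Y,X_{\Gamma'})=\Hom^*(Y,Y')$.
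Together with \eqref{graphs}, this proves (3).
\end{proof}

\section{Relation with Vop\v{e}nka's principle}

A class of graphs is \emph{rigid} if the only morphisms between its members are the identities.
There are rigid sets of graphs of every cardinality, because every small discrete category embeds fully in the category of graphs \cite[2.65]{AR}.
\emph{Vop\v{e}nka's principle} is the assertion that no proper class of graphs is rigid \cite[Chapter 6]{AR}.

By Theorem \ref{rigid}(1), $X_\Gamma$ is flat, has a free resolution of length one, and satisfies $X_\Gamma\otimes_Ak=0$.
Since $U$ is free over $A$, Lemma \ref{realize} provides $Z_\Gamma\in\cS$ with
\[
H(Z_\Gamma)\cong X_\Gamma\otimes_AU.
\]
From now on we regard $H(Z)$ as an $A$-module.
By Lemma \ref{induce}, $H(Z_\Gamma)$ is nonzero and filtered by shifts of $X_\Gamma$.

Let $\cT$ be $\cK$ or $\cS$.
For a rigid class $\cG$ of graphs, let $\cX_\cG$ consist of all shifts of the $X_\Gamma$ with $\Gamma\in\cG$, and set
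\[
\cL_\cG=\{Z\in\cT\mid H(Z)\in\Filt\cX_\cG\}.
\]

\begin{lemma}\label{LG}
The subcategory $\cL_\cG$ is localizing and contains $Z_\Gamma$ for all $\Gamma\in\cG$.
If $\Gamma\notin\cG$ and $\cG\cup\{\Gamma\}$ is rigid, then $\Hom(H(Z_\Gamma),H(Z))=0$ for all $Z\in\cL_\cG$. In particular, $Z_\Gamma\notin\cL_\cG$.
\end{lemma}

\begin{proof}
By Theorem \ref{rigid}, Proposition \ref{wide} applies to $\cX_\cG$.
The long exact sequence of $H$ then shows that $\cL_\cG$ is localizing.

Let $\Gamma$ be as in the second assertion.
By Lemma \ref{small}, a nonzero map from a shift of $X_\Gamma$ to a module in $\Filt\cX_\cG$ would induce a nonzero map to a member of $\cX_\cG$.
Theorem \ref{rigid}(3) excludes this.
As $H(Z_\Gamma)$ is filtered by shifts of $X_\Gamma$, the assertion follows.
\end{proof}

\begin{theorem}\label{proper class}
Suppose that $R$ is not locally a complete intersection, and let $\cT$ be $\cK$ or $\cS$.
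\begin{enumerate}
\item[$(1)$] For every cardinal $\lambda$, the power set of $\lambda$ embeds, as an ordered set, in the class of singly generated localizing subcategories of $\cT$.
\item[$(2)$] If Vop\v{e}nka's principle fails, then some localizing subcategory of $\cT$ has no colocalization functor.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Take a rigid set of $\lambda$ graphs.
To a subset $\cG$ assign $\Loc\big(\bigoplus_{\Gamma\in\cG}Z_\Gamma\big)$, which is contained in $\cL_\cG$.
By Lemma \ref{LG}, this subcategory contains $Z_\Gamma$ exactly when $\Gamma\in\cG$.

(2) Let $\cG$ be a rigid proper class, and suppose that $\cL_\cG$ has a colocalization functor $\gamma$.
Let $Q$ be an injective cogenerator of the category of graded $A$-modules.
By Brown representability, the functor $Z\mapsto\Hom(H(Z),Q)$ on $\cT$ is represented by an object $J$, with a universal map $e\colon H(J)\to Q$.

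A filtration of $H(\gamma J)$ has only a set of factors.
So $\gamma J\in\cL_{\cG_0}$ for some set $\cG_0\subseteq\cG$.
Choose $\Gamma\in\cG\setminus\cG_0$ and a nonzero map $H(Z_\Gamma)\to Q$.
This map equals $eH(g)$ for some $g\colon Z_\Gamma\to J$.
Since $Z_\Gamma\in\cL_\cG$, the morphism $g$ factors through $\gamma J$.
But $\Hom(H(Z_\Gamma),H(\gamma J))=0$ by Lemma \ref{LG}, a contradiction.
\end{proof}

\section{Classification for complete intersections}

We now drop the assumption on $R$ made in \S 2.
Stevenson \cite{St} proved the following.
If $R$ is the quotient of a regular local ring by a regular sequence, then the localizing subcategories of $\cS$ are in order-isomorphic correspondence with the subsets of
\[
\coprod_{\fp\in\operatorname{Sing}R}\mathbb{P}^{c(\fp)-1}_{\kappa(\fp)},
\]
where $c(\fp)$ is the codimension of $R_\fp$.
To pass from $\cS$ to $\cK$ we need one more fact.
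Its proof uses the familiar operators of Eisenbud \cite{E}.

\begin{lemma}\label{not acyclic}
Let $(R,\fm)$ be a complete local ring that is a complete intersection, and put $E_R=E_R(R/\fm)$.
If $Z\in\cK(\fm)$ is not acyclic, then $E_R\in\Loc Z$.
\end{lemma}

\begin{proof}
Write $R$ as the quotient of a complete regular local ring by a regular sequence, and induct on its length.
If $R$ is regular, then $\cK\simeq\cD$, and the assertion is part of Neeman's theorem.

Otherwise $R=P/(f)$, where $f$ is a nonzerodivisor and the lemma holds for $P$.
We may assume that each $Z^n$ is a direct sum of copies of $E_R$.
Let $\tilde Z^n$ be the corresponding direct sum of copies of $E_P$.
Multiplication by $f$ on $\tilde Z^n$ is surjective with kernel $Z^n$.
Extend the differential of $Z$ to a $P$-linear map $\tilde d$ on $\tilde Z$.
Then $\tilde d^{\,2}=tf$ for a unique $t$, and $t$ commutes with $\tilde d$.
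We obtain a complex
\[
C^n=\tilde Z^n\oplus\tilde Z^{n-1},\qquad\partial(a,b)=(\tilde da-tb,\;fa-\tilde db).
\]
The inclusion $z\mapsto(z,0)$ of $Z$ in $C$ has acyclic cokernel, because $f\colon\tilde Z/Z\to\tilde Z$ is bijective.
Hence $C$ is not acyclic, and $E_P\in\Loc C$ by induction.

The functor $\Hom_P(R,-)\colon K(\Inj P)\to\cK$ is exact and preserves direct sums.
It sends $E_P$ to $E_R$, and it sends $C$ to a termwise split extension of $Z[-1]$ by $Z$.
Therefore $E_R\in\Loc Z$.
\end{proof}

\begin{proposition}\label{ci}
If $R_\fp$ is a complete intersection, then the localizing subcategories of $\cS(\fp)$, and those of $\cK(\fp)$, form lattices isomorphic to power sets.
\end{proposition}

\begin{proof}
We may assume that $R$ is complete local with maximal ideal $\fp$.
Under Stevenson's correspondence, $\cS(\fp)$ corresponds to a set $\Sigma$.
Its localizing subcategories then correspond to the subsets of $\Sigma$.

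Let $K$ be the Koszul complex on generators of $\fp$, and put $Y=K\otimes_RE_R$.
Since $R$ is Gorenstein, $Y$ is an injective resolution of a shift of $K$.
So $Y$ is compact, and $Z\in\cK(\fp)$ is right orthogonal to all shifts of $Y$ exactly when $\Hom_R(K,Z)$ is acyclic.
As the cohomology of $Z$ is $\fp$-torsion, this means that $Z\in\cS(\fp)$.
Hence every $Z\in\cK(\fp)$ lies in a functorial triangle
\[
Z'\longrightarrow Z\longrightarrow Z''\longrightarrow Z'[1],\qquad Z'\in\Loc Y,\quad Z''\in\cS(\fp),
\]
and the functor $Z\mapsto Z''$ preserves direct sums.

Let $\cL\subseteq\cK(\fp)$ be localizing and not contained in $\cS(\fp)$.
By Lemma \ref{not acyclic} it contains $Y$.
Therefore $\cL=\{Z\mid Z''\in\cL\cap\cS(\fp)\}$.
Conversely, for a localizing subcategory $\cL_0$ of $\cS(\fp)$, the subcategory $\{Z\mid Z''\in\cL_0\}$ is localizing, contains $Y$, and meets $\cS(\fp)$ in $\cL_0$.
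Thus the localizing subcategories of $\cK(\fp)$ correspond to the subsets of $\Sigma$ with one point added.
\end{proof}

The two theorems announced in the introduction now follow.

\begin{theorem}\label{dichotomy}
Let $\cT$ be $\cK$ or $\cS$.
If $R$ is locally a complete intersection, then the localizing subcategories of $\cT$ form a lattice isomorphic to a power set.
Otherwise they do not form a set.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{local-global} and Proposition \ref{ci}, since a product of power sets is a power set.
The second follows from Theorem \ref{proper class}(1).
\end{proof}

\begin{theorem}\label{existence}
Let $\cT$ be $\cK$ or $\cS$. The following conditions are equivalent:
\begin{enumerate}
\item[$(1)$] every localizing subcategory of $\cT$ admits a colocalization functor;
\item[$(2)$] every localizing subcategory of $\cT$ is generated by a set;
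\item[$(3)$] $R$ is locally a complete intersection, or Vop\v{e}nka's principle holds.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $(2)\Rightarrow(1)$ was recalled in \S 2, and $(1)\Rightarrow(3)$ is Theorem \ref{proper class}(2).

If $R$ is locally a complete intersection, then by Theorem \ref{dichotomy} every localizing subcategory is generated by a set of minimal nonzero ones.
Each of these is generated by any of its nonzero objects, so (2) holds.

Finally, assume Vop\v{e}nka's principle.
Then every localizing subcategory of the homotopy category of a stable combinatorial model category is generated by one object \cite{CGR}.
Both $\cK$ and $\cS$ are such homotopy categories \cite{Be}, so (2) holds again.
\end{proof}

\end{document}
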